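\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=28mm]{geometry}
\usepackage[colorlinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{fact}[thm]{Fact}
\newtheorem{examp}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fa}{\mathfrak a}
\newcommand{\nb}{\bar{\mathfrak n}}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
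\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\sV}{\mathsf V}
\newcommand{\Zb}{\bar Z}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Branching laws with continuous spectrum]{Branching laws with continuous spectrum and a graded duality principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected linear reductive Lie group and $H$ a connected reductive algebraic subgroup. We determine the restriction to $H$ of every irreducible tempered representation of $G$, and in particular of every Discrete Series, with no assumption of admissibility or finiteness. Each multiplicity, in the continuous as well as in the discrete spectrum, is the value at $q=1$ (finite or infinite) of an explicit rational function computed on a maximal compact subgroup of $H$. This includes all tensor products of irreducible tempered representations. The same formula gives the Plancherel multiplicities of $L^2(G/H)$ for strongly tempered pairs, spherical or not. The proof uses Hodge theory on the complexified symmetric space of $H$.
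\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A unitary representation of a reductive Lie group $H$ is determined by a measure class on the unitary dual and a multiplicity function. A branching law specifies these two objects for the restriction to $H$ of an irreducible representation $\pi$ of a larger group $G$. The restriction is called admissible when it is a discrete sum with finite multiplicities, and for Discrete Series this case is well understood. It is however exceptional. In general there is a continuous spectrum made of several series, possibly together with a discrete one, and some multiplicities are finite while others are infinite.

For admissible restrictions of Discrete Series to a symmetric subgroup, the duality principle of {\O}rsted and Vargas \cite{OV} reduces the branching law to a problem for a maximal compact subgroup $L$ of $H$. Among the problems left open in \cite{OV} are the non-admissible case and the description of the continuous spectrum. We show that a reduction to $L$ always exists, provided one keeps track of a grading. It applies to all tempered representations, and the subgroup need not be symmetric.

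To state the result, let $G$ be the identity component of the group of real points of a connected complex reductive group $G_\CC$. Let $\theta$ be a Cartan involution, $K=G^\theta$, and $\g=\fk+\p$ the complexified Cartan decomposition. Let $H\subset G$ be a $\theta$-stable subgroup of the same kind, with $H_\CC$ an algebraic subgroup of $G_\CC$. Put $L=K\cap H$ and $\h=\fl+\p_\h$. We assume
\begin{equation}\label{eq:A}
\text{every ideal of $\g$ contained in $\h$ is contained in $\fk$.}
\end{equation}
This is no loss of generality. If $\g_1$ is the largest ideal of $\g$ in $\h$, then up to a finite cover $G=G_1\times G_2$ and $H=G_1\times H_2$. The pair $(G_2,H_2)$ satisfies \eqref{eq:A}, and $\res_H(\pi_1\boxtimes\pi_2)=\pi_1\boxtimes\res_{H_2}(\pi_2)$.

We attach a graded $K$-character to each irreducible tempered representation $\pi$. Suppose first that $\pi$ has real infinitesimal character. The classification (see \cite{Vo} and \cite[\S 9]{DV2}) assigns to $\pi$ a $\theta$-stable parabolic subalgebra $\q=\fm+\fu$ whose Levi subgroup $M$ is split modulo its center. Then $\pi$ is cohomologically induced from the spherical principal series of $M$ with parameter zero, twisted by a character. Choose a maximal torus of $K$ in $M$, and positive roots for $K$ which include those in $\fu\cap\fk$. Let $\Lambda$ be the highest weight of the lowest $K$-type of $\pi$. Let $d_1,\dots,d_a$ be the degrees of the basic invariants of the Weyl group of $M$ on a Cartan subspace of $\fm\cap\p$; central directions count with degree one. We put
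\begin{equation}\label{eq:chq}
\ch_q(\pi)=\prod_{i=1}^a(1-q^{d_i})\ \sum_{n\ge0}q^n\sum_{\beta}\chi_{\Lambda+\beta}.
\end{equation}
Here $\beta$ runs over the weights of $S^n(\q\cap\p)$ with multiplicity, and $\chi_\mu$ is the function given by Weyl's character formula, whether or not $\mu$ is dominant. For a Discrete Series, $\q$ is a Borel subalgebra, $a=0$, and \eqref{eq:chq} is Blattner's formula graded by the number of noncompact roots.

For an arbitrary irreducible tempered $\pi$, setting the continuous parameter equal to zero gives $\res_K(\pi)=\bigoplus_j\res_K(\pi_j)$. The finitely many $\pi_j$ are irreducible, tempered, of real infinitesimal character, and uniquely determined by $\res_K(\pi)$ \cite{Vo}. We put $\ch_q(\pi)=\sum_j\ch_q(\pi_j)$. This is the graded character of an $S(\p)$-module $\gr\pi$, defined in \ref{sub:qchar}. The same definitions apply to $H$.

\begin{thm}\label{thm:main}
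Assume \eqref{eq:A}. For irreducible tempered representations $\pi$ of $G$ and $\tau$ of $H$, and $0\le q<1$, put
\begin{equation}\label{eq:B}
B_{\pi,\tau}(q)=\int_L\ch_q(\pi)(l)\ \overline{\ch_q(\tau)(l)}\ \det\bigl(1-q\Ad(l)|_{\p_\h}\bigr)\,dl .
\end{equation}

a) $B_{\pi,\tau}$ is the Hilbert series of $(\gr\pi\otimes_{S(\p_\h)}\gr\bar\tau)^L$. It is a rational function with nonnegative integral Taylor coefficients. Hence the limit
\[
m(\pi,\tau)=\lim_{q\to1^-}B_{\pi,\tau}(q)\in\{0,1,2,\dots,\infty\}
\]
exists, and it is finite exactly when $B_{\pi,\tau}$ is a polynomial.

b) With $\mu_H$ the Plancherel measure of $H$,
\[
\res_H(\pi)\ \simeq\ \int^\oplus_{\widehat H}m(\pi,\tau)\,\tau\ d\mu_H(\tau).
\]
\end{thm}

There is a companion result for induction. Let $\fa_\h$ be a maximal abelian subspace of the real form of $\p_\h$. For $Y\in\fa_\h$, let $\rho_\g(Y)$ and $\rho_\h(Y)$ be half the sum of the positive eigenvalues of $\ad Y$ on $\g$ and on $\h$. We call $(G,H)$ \emph{strongly tempered} if
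\begin{equation}\label{eq:ST}
2\rho_\h(Y)<\rho_\g(Y)\qquad\text{for all }0\ne Y\in\fa_\h .
\end{equation}
This is the strict form of the Benoist--Kobayashi criterion \cite{BK} for $L^2(G/H)$ to be tempered.

\begin{thm}\label{thm:planch}
Let $(G,H)$ be strongly tempered. For an irreducible tempered representation $V$ of $G$ put
\begin{equation}\label{eq:BV}
B_V(q)=\int_L\ch_q(V)(l)\det\bigl(1-q\Ad(l)|_{\p_\h}\bigr)\,dl .
\end{equation}
Then $m(V)=\lim_{q\to1^-}B_V(q)$ exists in $\{0,1,\dots,\infty\}$, and
\[
L^2(G/H)\simeq\int^\oplus_{\widehat G}m(V)\,V\,d\mu_G(V).
\]
\end{thm}

We now discuss earlier work. The theory of admissible restrictions is due to Kobayashi \cite{Kob1}. In that case, multiplicity formulae for Discrete Series are found in the work of Gross--Wallach \cite{GW}, Duflo--Vargas \cite{DuV} and Paradan \cite{Pa}, and in \cite{OV}. In the presence of continuous spectrum, complete answers are known for particular families. Examples are tensor products for $SL(2,\RR)$ \cite{Re}, Holomorphic Discrete Series restricted to real forms \cite{OO}, and the Gan--Gross--Prasad pairs (see \cite{BP}). The closest general result is that of Harris, He and \'Olafsson \cite{HHO}. For Discrete Series $\pi$, they show that the multiplicity is constant along the continuous parameters, and they give a sufficient condition for finiteness; they do not give a formula for it. Finite and infinite multiplicities can coexist even for symmetric pairs \cite[Example 6.3]{Kob2}. For general $L^2(G/H)$, the asymptotic support of the Plancherel measure is studied in \cite{HO}. We know of no earlier formula for the multiplicities in the continuous spectrum which holds for general pairs.

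Formally, \eqref{eq:B} at $q=1$ is an Euler--Poincar\'e pairing of the kind considered by Prasad \cite{Pr}. As an alternating sum of dimensions it usually reads $\infty-\infty$. The content of Theorem~\ref{thm:main} is that the grading \eqref{eq:chq} resolves this correctly.

The grading comes from the Hodge filtration of Schmid and Vilonen \cite{ScV}, and we rely on the results of Davis and Vilonen \cite{DV1,DV2} about it. We also use three ideas from elsewhere. Plancherel multiplicities are ranks of integrals of matrix coefficients \cite[\S 6.2]{SV}. Relative Lie algebra homology can be read off from equivariant $\cD$-modules \cite{Ki,Li}. Integration on $L\backslash H/L$ can be transferred to $H_\CC/L_\CC$ \cite{FJ}.

The paper is organized as follows. Section~\ref{sec:temp} collects what we need on tempered representations. In Section~\ref{sec:geom} we realize the relative homology complex by invariant differential forms on $H_\CC/L_\CC$ with values in a $\cD$-module. The main step, Proposition~\ref{prop:lift}, is that temperedness allows these forms to be lifted to the $j_!$-extension of that module across the boundary. This has two consequences. In Section~\ref{sec:graded} we show that the graded complex has no higher homology, so that $B_V$ counts coinvariants. In Section~\ref{sec:period} we show that the integral of matrix coefficients is nondegenerate on the coinvariants. The two theorems are deduced in Section~\ref{sec:proof}, and Section~\ref{sec:ex} contains particular cases.

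\subsection{Notation}
Gothic letters denote complex Lie algebras, except that $\fa_\h$ is real, as is a maximal abelian subspace $\fa\supset\fa_\h$ of the real form $\p_\RR$ of $\p$. We write $G_u$, $H_u$ for the compact real forms of $G_\CC$, $H_\CC$ determined by $\theta$. Compact groups carry the Haar measure of mass one. We use the same letter for an irreducible unitary representation and its Harish-Chandra module, and $\bar\tau$ is the conjugate, or contragredient, of $\tau$. Mixed Hodge modules have complex coefficients, as in \cite{DV1,DV2}, and $\cD$-modules are algebraic left modules.

\section{Tempered representations and their Hodge filtration}\label{sec:temp}

\subsection{Localization}
Let $X$ be the flag variety of $G_\CC$, and let $\cD_\lambda$ be the sheaf of twisted differential operators for the infinitesimal character $\lambda$. We always take $\re\lambda$ dominant. Then $\cD_\lambda$-modules have no higher cohomology, and they are generated by global sections if $\re\lambda$ is regular \cite{BB}. Coherent $K_\CC$-equivariant $\cD_\lambda$-modules are regular holonomic. Twisted modules are monodromic $\cD$-modules on the base affine space $\tilde X\to X$. General results on $\cD$-modules and Hodge modules are applied to them by working on $\tilde X$.

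For a $K_\CC$-orbit $j_Q:Q\hookrightarrow X$, let $\theta_Q$ be the corresponding involution of the abstract Cartan algebra. The map $j_Q$ is affine.

\begin{fact}[\cite{HMSW}]\label{fact:temp}
Every irreducible tempered Harish-Chandra module has the form $\Gamma(X,j_{Q*}\gamma)$, where $\gamma$ is a $K_\CC$-equivariant line bundle on $Q$ with a $\lambda$-twisted connection. Here $\lambda=\lambda_0+\nu$, with $\lambda_0=\theta_Q\lambda_0$ real and dominant and $\nu=-\theta_Q\nu$ purely imaginary. Conversely, for any such data with $\nu=0$, all composition factors of $\Gamma(X,j_{Q*}\gamma)$ are tempered.
\end{fact}

\begin{fact}[{\cite[Theorem 1.3]{DV2}}]\label{fact:van}
If $\lambda$ is real and dominant and $\cP$ is a $\lambda$-twisted mixed Hodge module on $X$, then $H^i(X,F_p\cP)=0$ for all $i>0$ and all $p$.
\end{fact}

\subsection{The graded character}\label{sub:qchar}
An irreducible Harish-Chandra module $V$ with real infinitesimal character equals $\Gamma(X,\cM)$ for a unique irreducible $\cM$, and $\cM$ underlies a $K_\CC$-equivariant twisted Hodge module. Let $\gr V$ be the graded $(S(\p),K)$-module associated with the filtration $F_pV=\Gamma(X,F_p\cM)$, shifted so as to begin in degree zero.

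\begin{prop}
If $V$ is moreover tempered, the graded character of $\gr V$ is \eqref{eq:chq}.
\end{prop}
\begin{proof}
This is a restatement of results of Davis and Vilonen. Let $\mathcal Y$ be the closed $K_\CC$-orbit of the parabolic opposite to $\q$ in its partial flag variety. The preimage of $\mathcal Y$ in $X$ is smooth and closed, and it fibers over $\mathcal Y$ with fiber the flag variety of $M$. By \cite[Proposition 9.4]{DV2}, $\cM$ is the direct image of a Hodge module on this preimage, whose restriction to the fiber belongs to the twisted spherical principal series of $M$.

By \cite[Theorem 1.10]{DV2}, the graded module of that principal series is, up to a character, the ring of functions on the nilpotent cone of $\fm\cap\p$. By \cite{KR}, this ring has graded character $\prod_i(1-q^{d_i})\sum_nq^nS^n(\fm\cap\p)$. The direct image under the closed embedding multiplies the graded class by a line bundle and by the symmetric algebra of the normal bundle, which has fiber $\fu\cap\p$.

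By Fact~\ref{fact:van} we may compute global sections as Euler characteristics. The Borel--Weil--Bott theorem on $\mathcal Y$ then gives \eqref{eq:chq} for some character $\Lambda$ of $M\cap K$. The lowest piece of the Hodge filtration contains the lowest $K$-type \cite[Theorem 1.3]{DV1}, so $\Lambda$ is the highest weight of that $K$-type.
\end{proof}

For a general irreducible tempered $\pi$ we put $\gr\pi=\bigoplus_j\gr\pi_j$, with the $\pi_j$ as in the Introduction. This construction is compatible with outer tensor products, and $\ch_q(\bar\pi)=\overline{\ch_q(\pi)}$.

\subsection{The continuous parameter}
Hodge modules exist only for real $\lambda$. The next result lets us pass to all tempered representations. It is an analogue for imaginary deformations of \cite[Theorem 1.1]{DV2}.

\begin{prop}\label{prop:deform}
Let $V$ be irreducible and tempered, and write $\res_K(V)=\bigoplus_j\res_K(V_j)$ as above. Then $V$ has a $K$-stable good filtration whose associated graded $(S(\p),K)$-module is an iterated extension of the modules $\gr V_j$, with shifted gradings.
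\end{prop}
\begin{proof}
Write $V=\Gamma(X,j_{Q*}\gamma)$ as in Fact~\ref{fact:temp}. Consider the characters $\varphi$ for which the line bundle $\cO(\varphi)$ has a nowhere vanishing $K_\CC$-invariant section on $Q$. They span the $(-1)$-eigenspace of $\theta_Q$. Hence $\nu=\sum c_k\varphi_k$ with $c_k\in i\RR$, for such characters $\varphi_k$ with sections $f_k$. Thus $\gamma=\gamma_0\otimes\prod f_k^{c_k}$, where $\gamma_0$ is a $\lambda_0$-twisted connection on the same equivariant line bundle. Put $V^0=\Gamma(X,j_{Q*}\gamma_0)$.

Choose a smooth projective $K_\CC$-equivariant compactification $\hat Q\to X$ of $Q$ whose boundary is a divisor with simple normal crossings. In a local trivialization of $\tilde X$ over $\hat Q$, the two connections differ by $\sum c_k\,d\log f_k$. This form has purely imaginary residues. So the Deligne extension $\hat\gamma$ whose residues have real part in $[-1,0)$ is the same equivariant line bundle for $\gamma$ and for $\gamma_0$.

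For either connection, the logarithmic Spencer complex $\cD_{\hat Q}\otimes\bigwedge^\bullet T_{\hat Q}(-\log)\otimes\hat\gamma$ resolves the direct image from $Q$ to $\hat Q$. Indeed, locally this reduces to the one variable identity $\cD/\cD(t\partial_t-c)=\cO[t^{-1}]t^c$ for $\re c<0$. Therefore $V$, placed in degree zero, is the hypercohomology on $\hat Q$ of a complex with terms
\[
\textstyle\cD_{X\leftarrow\hat Q,\lambda}\otimes\bigwedge^iT_{\hat Q}(-\log)\otimes\hat\gamma ,
\]
and likewise for $V^0$ with $\lambda_0$. Filter both complexes by the order of the differential operator plus $i$. The associated graded complex is a Koszul complex which involves neither the twist nor the connection. It is thus the same in both cases, as an equivariant complex of $S(\g)$-modules.

For $\gamma_0$ this filtration computes the Hodge filtration of $j_{Q*}\gamma_0$, up to a shift \cite[3.11]{Sa2}. By strictness of the direct image \cite[2.14]{Sa2} and Fact~\ref{fact:van}, the hypercohomology of the graded complex is $\gr^FV^0$, concentrated in degree zero. By induction on $p$, the $p$-th filtered piece of the complex for $\gamma$ has hypercohomology only in degree zero, and these spaces form a filtration of $V$ with associated graded module $\gr^FV^0$.

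Finally take a composition series of the mixed Hodge module $j_{Q*}\gamma_0$. Morphisms of mixed Hodge modules are strict. By Fact~\ref{fact:van}, $\gr^FV^0$ is therefore an iterated extension of shifts of the graded modules of the composition factors of $V^0$. These factors are tempered by Fact~\ref{fact:temp} and have real infinitesimal character. Since $\res_K(V^0)=\res_K(V)$, they are the $V_j$.
\end{proof}

\subsection{Integrability and the period form}
For $Y\in\fa_\h$ let $\nb_Y\subset\g$ be the sum of the eigenspaces of $\ad Y$ with negative eigenvalue. We call a Harish-Chandra module $V$ \emph{$H$-integrable} if the following two conditions hold.
\begin{itemize}
\item[(I1)] For $0\ne Y\in\fa_\h$ and $k\ge1$, the action of $Y$ on $V/\nb_Y^kV$ is annihilated by a polynomial all of whose roots have real part less than $-2\rho_\h(Y)$.
\item[(I2)] The $K$-finite matrix coefficients of $V$ are integrable on $H$.
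\end{itemize}

\begin{lem}\label{lem:int}
If $(G,H)$ is strongly tempered, every irreducible tempered $V$ is $H$-integrable.
\end{lem}
\begin{proof}
We use standard results from \cite[Chapters 3--5]{Wa}. The coefficients of $V$ are bounded by multiples of Harish-Chandra's function $\Xi_G$, and $\Xi_G(\exp Y)\le C(1+|Y|)^de^{-\rho_\g(Y)}$. The density of the Haar measure of $H$ in polar coordinates is $O(e^{2\rho_\h(Y)})$. So \eqref{eq:ST} gives $\Xi_G\in L^1(H)$, which proves (I2).

The quotient $V/\nb_YV$ is a Harish-Chandra module for the centralizer of $Y$, so $Y$ satisfies a polynomial equation on it. Choose a closed chamber of $\fa$ containing $Y$, and let $\nb\supset\nb_Y$ be the sum of the negative root spaces. By Casselman's nonvanishing theorem for the centralizer, each eigenvalue of $Y$ on $V/\nb_YV$ also occurs on $V/\nb V$. By his criterion for temperedness, its real part is at most $-\rho_\g(Y)$. Since $\nb_Y^jV/\nb_Y^{j+1}V$ is a quotient of $\nb_Y^{\otimes j}\otimes V/\nb_YV$, (I1) follows.
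\end{proof}

For $V$ unitary and $H$-integrable we define the \emph{period form}
\[
P_V(v,w)=\int_H(h v,w)\,dh,\qquad v,w\in V .
\]
It is Hermitian. It factors through $V/\h V$, because a coefficient and all its derivatives are integrable.

\section{Relative homology and the complexified symmetric space}\label{sec:geom}

In this section $\cM$ is a coherent $K_\CC$-equivariant $\cD_\lambda$-module, and $V=\Gamma(X,\cM)$ is assumed to be $H$-integrable. By the \emph{Hodge case} we mean that $\lambda$ is real and $\cM$ is an equivariant twisted Hodge module.

\subsection{A de Rham model}
Let $n=\dim\p_\h$, and let $C^{-i}=(\bigwedge^i\p_\h\otimes V)^L$, $0\le i\le n$, be the complex of relative Lie algebra homology. Since $L$ is connected, $H^0(C)=V/\h V$.

The variety $Z=H_\CC/L_\CC$ is affine of dimension $n$ and has an invariant volume form $\omega$. The pull-back of $\cM$ under $H_\CC\times X\to X$, $(h,x)\mapsto h^{-1}x$, descends to an $H_\CC$-equivariant regular holonomic module $\cN$ on $Z\times X$, twisted in the direction of $X$. Its global sections are the regular functions $\phi:H_\CC\to V$ with $\phi(hl)=l^{-1}\phi(h)$. The group $H_\CC$ acts by left translation. An element $\xi\in\g$ acts in the variable $x$, and $\eta\in\h$ acts as a left invariant vector field in the variable $h$, by
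\begin{equation}\label{eq:act}
(\xi\phi)(h)=(\Ad(h^{-1})\xi)\,\phi(h),\qquad\nabla_\eta\phi=R_\eta\phi+\eta\,\phi .
\end{equation}

We write $\DR\cN=\Omega_Z^{n+\bullet}\otimes\cN$ for the de Rham complex in the direction of $Z$ only, in degrees $-n,\dots,0$. By \eqref{eq:act}, contraction with $\omega$ identifies
\begin{equation}\label{eq:inv}
C=\Gamma(Z\times X,\DR\cN)^{H_\CC}.
\end{equation}
In the Hodge case $\cN$ is a Hodge module. We index its filtration so that $F_p\cN$ is the descent of the pull-back of $F_p\cM$, and we put $F_p(\Omega^{n-i}\otimes\cN)=\Omega^{n-i}\otimes F_{p-i}\cN$. Then $F_pC^{-i}=(\bigwedge^i\p_\h\otimes F_{p-i}V)^L$.

\subsection{A compactification}
Fix positive roots of $\fa_\h$ in $\h$. Let $\bar N\subset H_\CC$ be the unipotent group of the negative roots, $A\subset H_\CC$ the torus with Lie algebra $\fa_\h\otimes\CC$, and $A_L=A\cap L_\CC$, a finite group. The map $(u,a)\mapsto uaL_\CC$ is an open embedding of $\bar N\times A/A_L$ into $Z$.

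Choose a subdivision of the closed positive chamber of $\fa_\h$ into cones which is projective and is regular for the cocharacter lattice of $A/A_L$. Choose it so fine that no weight of $\fa_\h$ in $\g$ takes both signs on one cone. Then each cone lies in a closed chamber of $\fa$.

\begin{fact}[{\cite{Vu}, \cite[\S\S 26, 29]{Ti}}]
The subdivision defines a smooth projective $H_\CC$-variety $\Zb\supset Z$, and $D=\Zb\setminus Z$ is a divisor with simple normal crossings. For a maximal cone with generators $Y_1,\dots,Y_r$, define coordinates on $A/A_L$ by $t_i(\exp\sum y_kY_k)=e^{-y_i}$. The embedding above extends to an open embedding of $\Omega=\bar N\times\CC^r$ into $\Zb$, and $D\cap\Omega$ has the equation $f=t_1\cdots t_r$. The $H_\CC$-translates of these charts cover $\Zb$.
\end{fact}

Let $j:Z\times X\to\Zb\times X$ be the inclusion, and let $\mathrm{pr}:\Zb\times X\to X$ be the projection. A vector field is called logarithmic if it is tangent to $D$.

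\subsection{Exponents along the boundary}
Fix a maximal cone and its chart $\Omega$. Put $\cD=\cD(\Omega)\otimes\cU(\g)$. Let $\cE\subset\cD$ be the subalgebra generated by $\CC[\Omega]$, the logarithmic vector fields and $\cU(\g)$.

\begin{lem}\label{lem:lattice}
There is a finitely generated $\cE$-submodule $\cL\subset\Gamma(\Omega\times X,j_*\cN)$ with the following properties.

a) For $c\in C^{-i}$, the coefficients of the form $c$ with respect to a basis of the bundle $\Omega^n_{\Zb}\otimes\bigwedge^iT_{\Zb}(-\log D)$ over $\Omega$ belong to $\cL$.

b) There is a polynomial $b$, all of whose roots have negative real part, such that
\[
b(s)f^s\cL\subset\cD[s]f^{s+1}\cL .
\]
\end{lem}
\begin{proof}
The space $\Gamma(\Omega\times X,j_*\cN)$ consists of the $A_L$-invariants in $\CC[\bar N\times A]\otimes V$. The algebra $\cE$ acts on the whole of the latter space by \eqref{eq:act}, commuting with $A_L$. Let $R\subset\CC[A]$ be the span of the characters $a^{-\beta}$ with $\beta\ge0$ on the cone. It is a finite module over $\CC[t_1,\dots,t_r]$, and $R\cE=\cE R$. Let $V_0\subset V$ be a finite dimensional $K$-stable generating subspace, regarded as a space of constant functions. Put $\cL_0=\cE RV_0$. This is a finitely generated $\cE$-module, stable under $R$ and $A_L$.

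Choose a closed chamber of $\fa$ containing the cone, with $\nb$ the sum of the negative root spaces in $\g$. Then $V=\cU(\nb+\fa)V_0$. Let $x\in\cU(\nb+\fa)$ have $A$-weight $-\beta$, so that $\beta\ge0$ on the cone. By \eqref{eq:act}, the element $\Ad(u)x$ of $\CC[\bar N]\otimes\cU(\g)\subset\cE$ sends the constant function $v\in V_0$ to $a^\beta xv$. Hence the constant function $xv$ lies in $a^{-\beta}\cL_0$. If $\beta(Y_i)\ge1$, then $a^{-\beta}\in t_iR$. Since $\nb_{Y_i}\subset\nb$, we obtain
\begin{equation}\label{eq:incl}
R\otimes V\subset\cL_0,\qquad R\otimes\nb_{Y_i}^kV\subset t_i\cL_0\quad\text{for large }k .
\end{equation}

Write $\partial_i=\partial/\partial t_i$. Again by \eqref{eq:act},
\[
t_i\partial_i(a^{-\beta}v)=a^{-\beta}\bigl(\beta(Y_i)-Y_i\bigr)v .
\]
By (I1) and \eqref{eq:incl}, there is a polynomial in $t_i\partial_i$, with roots of real part greater than $2\rho_\h(Y_i)$, which maps a finite set of generators $a^{-\beta}v$ of $\cL_0$ into $t_i\cL_0$. Now $t_i\cE=\cE t_i$, and $t_i\partial_i$ is central in $\cE$ modulo this ideal. So the polynomial maps all of $\cL_0$ into $t_i\cL_0$. Define
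\[
\cL=\prod_it_i^{-2\rho_\h(Y_i)-1}\cdot\cL_0^{A_L}.
\]
It is finitely generated over $\cE$, and $b_i(t_i\partial_i)\cL\subset t_i\cL$ for polynomials $b_i$ whose roots have real part greater than $-1$.

To prove a), identify the tangent space of $Z$ at $uaL_\CC$ with $\h/\fl\simeq\mathrm{Lie}(\bar NA)$ by translation. A root vector of weight $-\alpha$ corresponds to $a^{-\alpha}$ times a left invariant vector field on $\bar N$, and $Y_i$ corresponds to $-t_i\partial_i$. Hence $\omega$ is a constant multiple of
\[
\prod_it_i^{-2\rho_\h(Y_i)-1}\,du\wedge dt_1\wedge\dots\wedge dt_r .
\]
Moreover, $c$ is $\omega$ times a combination of wedge products of these basic logarithmic vector fields. The coefficients are $A_L$-invariant elements of $R\otimes V$. Now a) follows from \eqref{eq:incl}.

To prove b), note that $\partial_i(f^st_im)=f^s(t_i\partial_i+s+1)m$ for $m\in\cL$. Therefore, modulo $\cD[s]f^st_i\cL$,
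\[
b_i(-s-1)f^sm\equiv f^sb_i(t_i\partial_i)m\equiv0 .
\]
The same argument applies to $t_1\cdots t_{i-1}\cL$ in place of $\cL$. Taking $i=1,\dots,r$ in turn gives b) with $b(s)=\prod_ib_i(-s-1)$.
\end{proof}

Let $m_1,\dots,m_e$ generate $\cL$. Iterating b) gives, for $m\in\cL$ and $N\ge1$, a relation
\begin{equation}\label{eq:bern}
b^{(N)}(s)f^sm=\sum_kP_k(s)f^{s+N}m_k,\qquad P_k(s)\in\cD[s].
\end{equation}
Here $b^{(N)}(s)=b(s)\cdots b(s+N-1)$ has no zero with $\re s\ge0$.

\subsection{Extension across the boundary}
Let $\cP$ be a holonomic module on $\Zb\times X$ and $f$ a local equation of $D$. Let $\cP_f=\bigoplus_k\cP\otimes\partial_t^k\delta$ be the direct image of $\cP$ under the graph embedding of $f$, and put $s=-\partial_tt$. We index the decreasing Kashiwara--Malgrange filtration $\sV^\alpha\cP_f$ so that the eigenvalues of $-s$ on its $\alpha$-th graded piece have real part $\alpha$. Define
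\[
\cJ(\cP)=\{m\in\cP:\ m\otimes\delta\in\sV^{>0}\cP_f\}.
\]
Multiplying $f$ by a unit amounts to multiplying the coordinate $t$ by that unit, so $\cJ(\cP)$ is a globally defined $\cO$-submodule. It is stable under logarithmic vector fields. Indeed, if $\xi f=gf$, then $(\xi m)\otimes\delta=(\xi+g\partial_tt)(m\otimes\delta)$.

\begin{lem}\label{lem:J}
a) The canonical map $j_!\cN\to j_*\cN$ restricts to an isomorphism of $\cJ(j_!\cN)$ onto $\cJ(j_*\cN)$. We denote both sheaves by $\cJ$.

b) In the Hodge case, a section of $\cJ$ whose restriction to $Z\times X$ lies in $F_p\cN$ belongs to $F_pj_!\cN$.

c) We have $\cL\subset\cJ$. In the notation of \eqref{eq:bern}, the relation $b^{(N)}(0)m=\sum_kP_k(0)f^Nm_k$ holds in $j_!\cN$.
\end{lem}
\begin{proof}
The kernel and cokernel of $(j_!\cN)_f\to(j_*\cN)_f$ are supported on $t=0$, so their $\sV^{>0}$ vanishes. The functor $\sV^{>0}$ is exact. Hence the map is bijective on $\sV^{>0}$. Since $\cP\otimes\delta$ is the kernel of $t-f$ on $\cP_f$, this proves a).

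In a mixed Hodge module, a section of $\sV^{>0}$ which lies in $F_p$ on $t\ne0$ lies in $F_p$ \cite[3.2.1--3.2.3]{Sa1}. Also $F_{p+1}\cP_f=\bigoplus_kF_{p-k}\cP\otimes\partial_t^k\delta$. Applying both facts to $\cP=j_!\cN$ gives b).

For c) we use Malgrange's identification of $(j_*\cN)_f$ with $j_*\cN[s]f^s$. It sends $m\otimes\delta$ to $f^sm$, and $t$ acts by $s\mapsto s+1$. Let $\cL'$ be the subsheaf generated by $f^s\cL$ under $s$ and the differential operators on $\Omega\times X$. It is finitely generated, so it lies in some $\sV^\alpha$. By Lemma~\ref{lem:lattice}, $b(s)\cL'\subset t\cL'\subset\sV^{\alpha+1}$. If $\alpha\le0$, then $b(s)$ is invertible on the $\alpha$-th graded piece, so $\cL'\subset\sV^{>\alpha}$. The jumps of the filtration are discrete, and therefore $\cL'\subset\sV^{>0}$. Thus $\cL\subset\cJ$.

All terms of \eqref{eq:bern} lie in $\sV^{>0}$, so that relation also holds in $(j_!\cN)_f$. Pass to the cokernel of $\partial_t$, which is $j_!\cN$. All multiples of $s=-\partial_tt$ go to zero, and we obtain the last assertion.
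\end{proof}

\begin{prop}\label{prop:lift}
The inclusion \eqref{eq:inv} lifts to a map of complexes
\[
C\longrightarrow\Gamma(\Zb\times X,\DR j_!\cN),\qquad c\mapsto\hat c .
\]
In the Hodge case this map preserves the filtrations.
\end{prop}
\begin{proof}
We have $\Omega^n_{\Zb}\otimes\bigwedge^iT_{\Zb}(-\log D)=\Omega_{\Zb}^{n-i}(\log D)(-D)\subset\Omega^{n-i}_{\Zb}$. As $\cJ$ is stable under logarithmic vector fields, $\Omega^{n+\bullet}_{\Zb}(\log D)(-D)\otimes\cJ$ is a complex. It maps to $\DR j_!\cN$, and its composite map to $\DR j_*\cN$ is injective.

By Lemmas~\ref{lem:lattice} a) and \ref{lem:J} c), each $c\in C$ is a section of this subcomplex of $\DR j_*\cN$ over every chart. Both $c$ and the subcomplex are $H_\CC$-invariant, so $c$ is a global section. This defines $\hat c$. The last assertion is Lemma~\ref{lem:J} b).
\end{proof}

Put $\cH^i=R^i\mathrm{pr}_*\DR j_!\cN$. These are regular holonomic $\cD_\lambda$-modules, the cohomology of the $!$-direct image of $\cN$ under the affine map $Z\times X\to X$. Therefore
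\begin{equation}\label{eq:artin}
\cH^i=0\quad\text{for }i<0 .
\end{equation}
Consider the maps
\begin{equation}\label{eq:retract}
H^i(C)\to\mathbb H^i(\Zb\times X,\DR j_!\cN)\to H^i\bigl(\Gamma(Z\times X,\DR\cN)\bigr)\to H^i(C).
\end{equation}
The first is given by Proposition~\ref{prop:lift}. The second is restriction; here we use that the terms of $\DR\cN$ have no higher cohomology, because $Z$ is affine and $\cM$ has none. The third is the projection onto the $H_\CC$-invariants. The composite is the identity. The second space equals $\Gamma(X,\cH^i)$, and so
\begin{equation}\label{eq:inj}
V/\h V=H^0(C)\longrightarrow\Gamma(X,\cH^0)\quad\text{is injective.}
\end{equation}

\section{The graded Duality Theorem}\label{sec:graded}

\begin{thm}\label{thm:koszul}
Let $V$ be an irreducible $H$-integrable Harish-Chandra module with real infinitesimal character. Then the $L$-invariant part $(\bigwedge^\bullet\p_\h\otimes\gr V)^L$ of the Koszul complex has homology only in degree zero.
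\end{thm}
\begin{proof}
We are in the Hodge case, and the complex in question is $\gr^FC$. By Saito's theorem \cite[2.14]{Sa2}, the $\cH^i$ are twisted mixed Hodge modules and $R^i\mathrm{pr}_*F_p\DR j_!\cN=F_p\cH^i$. Fact~\ref{fact:van} then gives
\[
\mathbb H^i(\Zb\times X,F_p\DR j_!\cN)=\Gamma(X,F_p\cH^i)\subset\Gamma(X,\cH^i).
\]
By Fact~\ref{fact:van} for $\cM$, the terms of $F_p\DR\cN$ have no higher cohomology on $Z\times X$. So \eqref{eq:retract} has a filtered version, compatible with the unfiltered one, and $H^i(F_pC)$ injects into $\Gamma(X,F_p\cH^i)$.

By \eqref{eq:artin} we get $H^i(F_pC)=0$ for $i<0$. Moreover, the injection of $H^0(F_pC)$ into $\Gamma(X,\cH^0)$ factors through $H^0(C)$. Hence $H^0(F_{p-1}C)\to H^0(F_pC)$ is injective for all $p$. The long exact sequence of the pair $F_{p-1}C\subset F_pC$ now gives $H^i(\gr^F_pC)=0$ for $i<0$.
\end{proof}

\begin{cor}\label{cor:count}
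Let $(G,H)$ be strongly tempered and $V$ irreducible and tempered. Then $B_V$ is the Hilbert series of $(\gr V/\p_\h\gr V)^L$, it is a rational function, and
\[
\dim V/\h V=\lim_{q\to1^-}B_V(q).
\]
\end{cor}
\begin{proof}
Let $V_j$ be as in Proposition~\ref{prop:deform}. By Lemma~\ref{lem:int}, Theorem~\ref{thm:koszul} applies to each $V_j$. By \eqref{eq:BV}, $B_{V_j}$ is the graded Euler characteristic of $(\bigwedge^\bullet\p_\h\otimes\gr V_j)^L$. So it is the Hilbert series of the homology in degree zero. This homology is a finitely generated graded module over the finitely generated algebra $S(\p)^L$, so the series is rational. Summing over $j$ gives the first two assertions.

Now filter $C$ by means of the filtration of $V$ in Proposition~\ref{prop:deform}. By the long exact sequences, $\gr C$ has homology only in degree zero, and the total dimension of this homology is $\sum_j\lim_{q\to1^-}B_{V_j}(q)$. The vanishing gives exact sequences
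\[
0\to H^0(F_{p-1}C)\to H^0(F_pC)\to H^0(\gr_pC)\to0 .
\]
The filtration is bounded below and exhaustive, so $H^0(C)$ has the same dimension, finite or infinite.
\end{proof}

\section{Nondegeneracy of the period form}\label{sec:period}

\subsection{Hermitian duality}
We recall results of Kashiwara \cite{Ka}; see also \cite[\S 3.1]{DV1} and \cite[\S 2.1]{DV2}.

\begin{fact}\label{fact:herm}
A regular holonomic module $\cP$ has a regular holonomic Hermitian dual $\cP^h$, with a perfect pairing $S(m,\overline{m'})$ whose values are distributions. The pairing is linear over holomorphic differential operators in $m\in\cP$, and over their conjugates in $\overline{m'}$. The functor $\cP\mapsto\cP^h$ is an exact contravariant involution. It commutes with smooth pull-back and exchanges $j_!$ with $j_*$. It commutes with proper direct image. For a projection, the pairing of two classes in degree zero which are represented by forms of top degree is, up to a nonzero constant, the fiber integral of their pairing.
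\end{fact}

If $\cP$ is a $\cD_\lambda$-module on $X$, then $\cP^h$ is a $\cD_{\bar\lambda}$-module. For global sections $v,w$, the distribution $S(v,\bar w)$ on $\tilde X$ is homogeneous. It is a distribution vector in a spherical principal series of the group $G_\CC$. Let $\int_X$ denote the $G_u$-invariant functional on this principal series. Following \cite{ScV}, we put
\[
\langle v,w\rangle=\int_XS(v,\bar w),\qquad\text{and we also put}\qquad\Phi_{v,w}(g)=\int_Xg\cdot S(v,\bar w)\quad(g\in G_\CC).
\]
The pairing $\langle\,,\rangle$ is invariant under $\mathrm{Lie}(G_u)$. The function $\Phi_{v,w}$ is the Poisson transform of $S(v,\bar w)$, a real analytic function on $G_u\backslash G_\CC$. Since $\re\lambda$ is dominant, the Poisson transform is injective \cite{Hel}.

\begin{lem}\label{lem:sep}
Let $\cP$ be a regular holonomic $\cD_\lambda$-module and $0\ne v\in\Gamma(X,\cP)$. Then $\langle v,w\rangle\ne0$ for some $w\in\Gamma(X,\cP^h)$.
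\end{lem}
\begin{proof}
Suppose not. By invariance, $\langle xv,yw\rangle=0$ for all $x,y\in\cU(\g)$ and all $w$. So all derivatives of $\Phi_{v,w}$ vanish at the identity, and $S(v,\bar w)=0$. If $\re\lambda$ is regular, the sections $w$ generate $\cP^h$. Then $v=0$, a contradiction.

In general, let $\cQ$ be the quotient of $\cP^h$ by the submodule generated by its global sections. Then $\Gamma(X,\cQ)=0$ and $v\in\Gamma(X,\cQ^h)$. It suffices to show that $\Gamma(X,\cQ^h)=0$.

Let $\mu$ be a regular dominant weight and $E$ the irreducible $G_\CC$-module of lowest weight $-\mu$. The sheaf $\cQ^h(\mu)\otimes E$ has a filtration with quotients $\cQ^h(\mu+\eta)$, where $\eta$ runs over the weights of $E$. Each $\mu+\eta$ is a sum of positive roots. As $\re\lambda$ is dominant, $\lambda+\mu+\eta$ is conjugate to $\lambda$ only if $\mu+\eta=0$. Hence $\Gamma(X,\cQ^h)$ is the summand of $\Gamma(X,\cQ^h(\mu))\otimes E$ with generalized infinitesimal character $\lambda$. In the same way, $\Gamma(X,\cQ)$ is the summand of $\Gamma(X,\cQ(\mu))\otimes E$ belonging to $\bar\lambda$.

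The regular case and a $G_u$-invariant inner product on $E$ give an invariant pairing of these two tensor products with zero left kernel. By invariance, the summand for $\lambda$ is orthogonal to all summands except that for $\bar\lambda$. The latter is zero, and so is the former.
\end{proof}

\subsection{The period as a pairing of direct images}
We keep the notation of Section~\ref{sec:geom}. By Fact~\ref{fact:herm}, $\cN^h$ is the module built from $\cM^h$, and $(j_!\cN)^h=j_*\cN^h$. Choose an $H_u$-invariant Hermitian metric on $\cO(D)$, and let $\kappa$ be the squared norm of the canonical section.

\begin{lem}\label{lem:reg}
Let $v\in V^L=C^0$ and $\eta\in\Gamma(Z\times X,\Omega^n_Z\otimes\cN^h)$. The current $\kappa^sS(\hat v,\bar\eta)$ on $\Zb\times X$, defined for large $\re s$, extends holomorphically to a neighborhood of $\re s\ge0$. Its value at $s=0$ is $S(\hat v,\bar\eta)$.
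\end{lem}
\begin{proof}
The statement is local. By equivariance we may work on a relatively compact open subset of $\Omega\times X$, and we may replace $\kappa$ by $|f|^2$, since their ratio is smooth and positive. Let $m'$ be the coefficient of $\eta$ and put $T=S(\cdot,\overline{m'})$. This is a $\cD$-linear map from $j_!\cN$ to distributions. The coefficient $m$ of $\hat v$ lies in $\cL$. From \eqref{eq:bern} we get
\[
b^{(N)}(s)\,|f|^{2s}T(m)=\sum_kP_k(s)\bigl(|f|^{2s}f^NT(m_k)\bigr)
\]
on $f\ne0$. The distributions have finite order, so for large $\re s$ this holds everywhere.

Take $N$ large compared with the orders of the $T(m_k)$. The function $|f|^{2s}f^N$ is holomorphic in $\re s>-1/2$ with values in $C^{N-2}$. So the right side is holomorphic there. At $s=0$ it equals $T(\sum_kP_k(0)f^Nm_k)$, which is $b^{(N)}(0)T(m)$ by Lemma~\ref{lem:J} c). Since $b^{(N)}$ has no zero with $\re s\ge0$, the lemma follows.
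\end{proof}

\begin{thm}\label{thm:nondeg}
If $V$ is irreducible, unitary and $H$-integrable, then $P_V$ is nondegenerate on $V/\h V$.
\end{thm}
\begin{proof}
Write $V=\Gamma(X,\cM)$, and let $v\in V^L$ have nonzero image in $V/\h V$. By \eqref{eq:inj}, $\hat v$ defines a nonzero section of $\cH^0$. By Fact~\ref{fact:herm}, $(\cH^0)^h=R^0\mathrm{pr}_*\DR j_*\cN^h$. As $Z$ is affine and $\Gamma(X,\cdot)$ is exact, each global section of this sheaf is represented by some $\eta\in\Gamma(Z\times X,\Omega_Z^n\otimes\cN^h)$. So Lemma~\ref{lem:sep} shows that the conjugate linear functional
\[
I(\eta)=\int_X\int_{\Zb}S(\hat v,\bar\eta)
\]
is not zero.

By Lemma~\ref{lem:reg}, $I(\eta)$ is obtained by analytic continuation from the integral of $\kappa^sS(\hat v,\bar\eta)$. For large $\re s$ this current is determined by its restriction to $Z\times X$, where the construction is equivariant. Hence $I$ is $H_u$-invariant. By averaging we find an $H_\CC$-invariant $\eta$ with $I(\eta)\ne0$. As in \eqref{eq:inv}, it corresponds to a vector $w\in\Gamma(X,\cM^h)^L$. Over $hL_\CC\in Z$ the current $S(\hat v,\bar\eta)$ is $h\cdot S(v,\bar w)\,\omega\wedge\bar\omega$. Thus $I(\eta)$ is the value at $s=0$ of the continuation of
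\begin{equation}\label{eq:zeta}
\int_Z\kappa^s\,\Phi_{v,w}\ \omega\wedge\bar\omega .
\end{equation}

We compute $\Phi_{v,w}$. The functional $\langle\cdot,w\rangle$ on $V$ is $K$-finite and $L$-fixed. So it equals $(\cdot,w')$ for some $w'\in V^L$. Let $Y\in\p_\RR$. Since $iY\in\mathrm{Lie}(G_u)$, the operator $Y$ is symmetric for $\langle\,,\rangle$. Therefore
\[
\frac{d^k}{dt^k}\Phi_{v,w}(\exp tY)\Big|_{t=0}=\sum_i\binom ki\langle Y^iv,Y^{k-i}w\rangle=((2Y)^kv,w').
\]
By analyticity,
\begin{equation}\label{eq:double}
\Phi_{v,w}(\exp Y)=(\exp(2Y)v,w').
\end{equation}

The function $\Phi_{v,w}$ is left $H_u$-invariant. In the polar decomposition $Z=H_u\exp(\fa_\h^+)L_\CC$, the invariant measure has density proportional to $\prod_{\alpha>0}(\sinh2\alpha(Y))^{m_\alpha}$, where $m_\alpha$ are the root multiplicities of $H$ \cite{FJ}. This is the density of the Haar measure of $H=L\exp(\fa_\h^+)L$ at the point $2Y$. So by \eqref{eq:double} and (I2), $\Phi_{v,w}$ is integrable on $Z$, and its integral is a nonzero constant times $P_V(v,w')$.

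In particular \eqref{eq:zeta} is holomorphic for $\re s>0$ and continuous for $\re s\ge0$. Hence $I(\eta)$ is a constant multiple of $P_V(v,w')$, and $P_V(v,w')\ne0$.
\end{proof}

\section{Proof of the branching laws}\label{sec:proof}

Lemma~\ref{lem:int}, Corollary~\ref{cor:count} and Theorem~\ref{thm:nondeg} show that for a strongly tempered pair and every irreducible tempered $V$,
\begin{equation}\label{eq:rank}
\operatorname{rank}P_V=\dim V/\h V=\lim_{q\to1^-}B_V(q).
\end{equation}
It remains to identify these ranks with multiplicities. The argument is the standard one, as in \cite[\S 6.2]{SV}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $Y\in\fa_\h$, the equality $\rho_\g(Y)=\rho_\h(Y)$ means that $\ad Y$ vanishes on an $H$-stable complement of $\h$ in $\g$. The elements of $\h$ with this property form an ideal of $\g$. So \eqref{eq:A} gives $\rho_\h(Y)<\rho_\g(Y)$ for $Y\ne0$. In other words, $G\times H$ and its diagonal subgroup $H$ form a strongly tempered pair. For $V=\pi\boxtimes\bar\tau$ we have $B_V=B_{\pi,\tau}$, so a) is Corollary~\ref{cor:count}.

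For $K$-finite $v,w\in\pi$ put $c(h)=(\pi(h)v,w)$. Then $|c|\le C\,\Xi_G$. Since $\rho_\h<\rho_\g$, we have $c\in L^2(H)$ and $c\,\Xi_H\in L^1(H)$. A continuous positive definite function in $L^2(H)$ is a coefficient of the regular representation. Hence
\[
\res_H(\pi)\simeq\int^\oplus M_\tau\otimes\tau\ d\mu_H(\tau)
\]
for some Hilbert spaces $M_\tau$.

Let $v_\tau$ be the components of $v$. For an $L$-finite $x\in\tau$, let $v_\tau(x)\in M_\tau$ be the contraction of $v_\tau$ with $(\cdot,x)$. We have $c(h)=\int\operatorname{Tr}(\tau(h)A_\tau)\,d\mu_H(\tau)$, where the integrable field of trace class operators $A_\tau$ is given by $(A_\tau y,x)=(v_\tau(x),w_\tau(y))$. By uniqueness in Fourier inversion, $A_\tau$ is the Plancherel transform of $c$. As $c\,\Xi_H$ is integrable, the entries of this transform between $L$-finite vectors are given by convergent integrals. Thus, for almost all $\tau$,
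\begin{equation}\label{eq:gram}
(v_\tau(x),w_\tau(y))=\int_Hc(h)\overline{(\tau(h)x,y)}\,dh=P_{\pi\boxtimes\bar\tau}(v\otimes\bar x,w\otimes\bar y).
\end{equation}
Let $v$ and $w$ run over a countable basis of the $K$-finite vectors. For almost all $\tau$, \eqref{eq:gram} holds for all of them and the $v_\tau$ are total in $M_\tau\otimes\tau$. The vectors $v_\tau(x)$ are then total in $M_\tau$. So $\dim M_\tau=\operatorname{rank}P_{\pi\boxtimes\bar\tau}$, and b) follows from \eqref{eq:rank}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:planch}]
For right $K$-finite $\phi\in C_c^\infty(G)$ put $\phi^H(g)=\int_H\phi(gh)\,dh$. These functions are dense in $L^2(G/H)$, and
\[
(\phi^H,\psi^H)=\int_H(R(h)\phi,\psi)_{L^2(G)}\,dh .
\]
By \cite{CHH}, the integrand is bounded by $C\,\Xi_G(h)\|\phi\|\|\psi\|$, where $C$ depends only on the right $K$-types. Since $\Xi_G\in L^1(H)$, the map $\phi\mapsto\phi^H$ and this formula extend to all right $K$-finite elements of $L^2(G)=\int^\oplus\bar V\otimes V\,d\mu_G(V)$. The same bound holds in each fiber. So by Fubini's theorem
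\[
(\phi^H,\psi^H)=\int\bigl((\,,)_{\bar V}\otimes P_V\bigr)(\phi_V,\psi_V)\,d\mu_G(V).
\]
The fields $\phi_V$ may be multiplied by indicator functions of measurable sets. Hence $P_V\ge0$ almost everywhere, and $L^2(G/H)\simeq\int^\oplus\bar V\otimes M_V\,d\mu_G(V)$, with $M_V$ the Hausdorff completion of $V$ for $P_V$. Now apply \eqref{eq:rank} and $B_{\bar V}=B_V$.
\end{proof}

\section{Consequences and examples}\label{sec:ex}

\subsection{General consequences}
We assume \eqref{eq:A}. The function $B_{\pi,\tau}$ depends only on $\res_K(\pi)$ and $\res_L(\tau)$. This gives the next corollary. Its first assertion is due to \cite{HHO} when $\pi$ is a Discrete Series.

\begin{cor}
For $\pi$ irreducible and tempered, the multiplicity in $\res_H(\pi)$ is almost everywhere constant on each series $\nu\mapsto\mathrm{Ind}_P^H(\delta\otimes e^{i\nu})$ of the Plancherel formula of $H$. Two irreducible tempered representations of $G$ which are equivalent on $K$ are unitarily equivalent on $H$.
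\end{cor}

Theorem~\ref{thm:main} for the diagonal subgroup of $G\times G$ gives:

\begin{cor}
Let $G$ be semisimple and $\pi_1,\pi_2$ irreducible and tempered. Then $\pi_1\otimes\pi_2\simeq\int^\oplus m(\tau)\,\tau\,d\mu_G(\tau)$, where
\[
m(\tau)=\lim_{q\to1^-}\int_K\ch_q(\pi_1)\,\ch_q(\pi_2)\,\overline{\ch_q(\tau)}\,\det(1-q\Ad(k)|_\p)\,dk .
\]
\end{cor}

It is asked in \cite[Section 2]{OV} whether $(\h,L)$-morphisms between Discrete Series extend to the Hilbert spaces without the assumption of admissibility. The next corollary gives the answer.

\begin{cor}\label{cor:auto}
Let $\pi$ be irreducible and tempered, and let $\tau$ be a Discrete Series of $H$. Every $(\h,L)$-morphism from the Harish-Chandra module of $\pi$ to that of $\tau$ extends to a bounded operator if and only if $B_{\pi,\tau}$ is a polynomial.
\end{cor}
\begin{proof}
Put $V=\pi\boxtimes\bar\tau$. The morphisms are the linear functionals on $V/\h V$. The point $\tau$ is an atom of $\mu_H$. So by \eqref{eq:gram} and Theorem~\ref{thm:nondeg}, $P_V$ makes $V/\h V$ a pre-Hilbert space with completion $M_\tau$. The bounded morphisms are the continuous functionals. All functionals on a pre-Hilbert space are continuous if and only if its dimension is finite.
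\end{proof}

\subsection{Examples}
Write $\langle\,,\rangle_L$ for the inner product of characters of $L$. Let $\tau$ have real infinitesimal character and data $(\q=\fm+\fu,\Lambda,d_i)$ in $H$. Multiplying \eqref{eq:chq} by the determinant turns \eqref{eq:B} into a finite sum:
\begin{equation}\label{eq:finite}
B_{\pi,\tau}(q)=\prod_i(1-q^{d_i})\sum_S(-q)^{|S|}\bigl\langle\ch_q(\pi),\chi_{\Lambda-\langle S\rangle}\bigr\rangle_L .
\end{equation}
Here $S$ runs over the subsets of a basis of weight vectors of $\fu\cap\p_\h$, and $\langle S\rangle$ is the sum of the weights in $S$.

\begin{examp}[Holomorphic Discrete Series]
Let $(G,H)$ be a symmetric pair, and let $\pi$ be a Holomorphic Discrete Series with lowest $K$-type $W$. In the conventions of \cite{OV}, $\ch_q(\pi)=\sum_nq^nS^n(\p^-)\otimes W$.

Suppose that $H/L\to G/K$ is holomorphic, so that $\p^-=\p_\h^-+\p_{\h_0}^-$, where $H_0$ is the associated subgroup. Let $\tau$ be holomorphic with lowest $L$-type $E$. In \eqref{eq:B} the determinant cancels the symmetric algebras of $\p_\h^+$ and $\p_\h^-$. Hence
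\[
B_{\pi,\tau}(q)=\sum_nq^n\dim\Hom_L\bigl(E,S^n(\p_{\h_0}^-)\otimes W\bigr).
\]
At $q=1$ this is $\dim\Hom_L(E,\cU(\h_0)W)$, the multiplicity given by the Duality Theorem of \cite{OV}.

If instead $H/L$ is a real form of $G/K$, then $\p^-\simeq\p_\h$ as $L$-modules. So $B_{\pi,\tau}=\langle W,\ch_q(\tau)\rangle_L$ for all $\tau$. We recover the known equivalence $\res_H(\pi)\simeq L^2(H\times_LW)$; compare \cite{OO}.
\end{examp}

\begin{examp}[Finite multiplicities in the continuous spectrum]
For the spherical principal series of $SL(2,\RR)$ we have $\ch_q=\sum_{k\in\mathbb Z}q^{|k|}z^{2k}$. For the tensor product of two of them, and $\tau$ spherical, \eqref{eq:finite} gives $B=(1-q^2)\sum_kq^{2|k|}=1+q^2$. This is the classical multiplicity two \cite{Re}.

Next let $G=Spin(4,1)$ and $K=SU(2)\times SU(2)$. Write $\chi_k$ for the character of $SU(2)$ of dimension $k+1$. Let $\pi$ be the Discrete Series with lowest $K$-type $\chi_a\boxtimes\chi_b$, where $a\ge b+2$. Then $\ch_q(\pi)=\sum_nq^n\chi_{a+n}\boxtimes\chi_b\chi_n$. For spherical $\tau$ we have $\Lambda=0$, a single degree $d_1=2$, and a single weight $(1,1)$ in $\fu\cap\p$. The term of \eqref{eq:finite} with $S\ne\emptyset$ vanishes. So for $\pi\otimes\bar\pi$,
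\[
B=(1-q^2)\sum_n(\min(b,n)+1)q^{2n}=1+q^2+\dots+q^{2b}.
\]
The spherical principal series occurs in $\pi\otimes\bar\pi$ with multiplicity $b+1$.
\end{examp}

\begin{examp}[Infinite multiplicities]
Consider the symmetric pair $G=SU(2,1)$, $H=SO_0(2,1)$. Here $L=SO(2)$ is a maximal torus of $SU(2)\subset K$, and $\p_\h$ has weights $z^{\pm1}$. Let $\pi$ be a Discrete Series which is neither holomorphic nor antiholomorphic, with lowest $K$-type of dimension $k+1$. Both positive noncompact roots take the value $1$ on the compact coroot. So on $L$ we have $\ch_q(\pi)=\sum_n(n+1)q^n\chi_{k+n}$.

For the Discrete Series $\tau$ with lowest $L$-type $z^{\pm m}$, $m\ge1$, \eqref{eq:finite} gives
\[
B_{\pi,\tau}=\langle\ch_q(\pi),z^m\rangle_L-q\langle\ch_q(\pi),z^{m-1}\rangle_L=\sum_{\substack{n\ge\max(0,m-k)\\ n\equiv m-k\ (2)}}q^n .
\]
For the principal series it gives $B_{\pi,\tau}=(1-q^2)\sum_{n\equiv k\,(2)}(n+1)q^n$. All these functions have a pole at $q=1$. So $\res_H(\pi)$ is a countably infinite multiple of $L^2(H)$. By Corollary~\ref{cor:auto}, for each Discrete Series $\tau$ of $H$ there are $(\h,L)$-morphisms from $\pi$ to $\tau$ with no bounded extension.
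\end{examp}

\section{Further perspectives}

Three questions are not settled here. First, we determine the unitary equivalence class of $\res_H(\pi)$, but not explicit kernels for the symmetry breaking operators. Second, Theorem~\ref{thm:planch} leaves out the tempered spaces for which $2\rho_\h(Y)=\rho_\g(Y)$ for some $Y\ne0$. Third, Theorems~\ref{thm:koszul} and \ref{thm:nondeg} do not assume temperedness, but they do require $H$-integrability. It would be interesting to know what replaces them for unitary representations whose restriction is not tempered.

\section{Partial list of symbols and definitions}
\noindent
-- $\ch_q(\pi)$, $B_{\pi,\tau}$, $B_V$, $m(\pi,\tau)$, $\rho_\g$, $\rho_\h$, strongly tempered pair: Section 1.\\
-- $X$, $\cD_\lambda$, $\gr\pi$, $\nb_Y$, $H$-integrable module, period form $P_V$: Section~\ref{sec:temp}.\\
-- $C$, $Z$, $\Zb$, $D$, $\cN$, $\DR$, $\cL$, $\cJ$, $\hat c$, $\cH^i$: Section~\ref{sec:geom}.\\
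-- $\cP^h$, $S$, $\langle\,,\rangle$, $\Phi_{v,w}$: Section~\ref{sec:period}.

\end{document}
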